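\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\hig}{\mathrm{Hig}}
\newcommand{\bs}{\mathrm{BS}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dig}{dig}

\begin{document}

\title{On the Haagerup property of Higman groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Higman group on $k$ generators has the Haagerup property for every $k\geq 5$.
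The exponent $2$ in each defining relation may be replaced by any integer of absolute value at least $2$.
This is deduced from a general criterion for polygons of groups, in which measured walls of the vertex groups are glued along random subtrees of the associated complex.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

A countable group has the \textit{Haagerup property} if it admits a metrically proper action on a Hilbert space by affine isometries.
The property goes back to Haagerup's work on free groups \cite{haagerup}, and by Higson--Kasparov \cite{hk} it implies the Baum--Connes conjecture with coefficients.
It is preserved by amalgamation over finite subgroups, but not by amalgamation over infinite ones, even when both factors are amenable (see \cite{ccjjv}).

In this paper we study this property for the groups
\[\hig_k=\langle \, a_i\ (i\in \Z/k\Z)\mid a_ia_{i+1}a_i^{-1}=a_{i+1}^2\, \rangle,\quad k\geq 4,\]
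of Higman \cite{higman}, which are infinite and have no nontrivial finite quotient.
They are obtained from copies of the solvable Baumslag--Solitar group $\bs(1, 2)$ by amalgamations over infinite cyclic groups and over a free group of rank $2$.
As far as we know, it had not been decided for any $k\geq 4$ whether $\hig_k$ has the Haagerup property.
We settle this for all $k\geq 5$.

\begin{thm}\label{thm-main}
Let $k\geq 5$, and for $i\in \Z/k\Z$ let $n_i$ be an integer with $|n_i|\geq 2$.
Then the group
\[G=\langle \, a_i\ (i\in \Z/k\Z)\mid a_ia_{i+1}a_i^{-1}=a_{i+1}^{n_i}\, \rangle\]
has the Haagerup property.
In particular, $\hig_k$ has the Haagerup property for every $k\geq 5$.
\end{thm}

Horbez--Huang \cite{hh} proved that every countable group measure equivalent to this $G$ is virtually isomorphic to $G$, and that all free ergodic probability-measure-preserving actions of $\hig_k$ with $k\geq 5$ are $W^*$-superrigid.
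Theorem \ref{thm-main} shows that both forms of rigidity are compatible with the Haagerup property.

The group $G$ acts on a CAT(0) polygonal complex $X$, whose geometry is studied in \cite{hh} and, for $\hig_4$, by Martin \cite{martin}.
This action is not proper, since the groups $B_i=\langle a_i, a_{i+1}\rangle$ fix vertices.
In fact $G$ has no proper action on a CAT(0) cube complex, because it has distorted infinite cyclic subgroups \cite{haglund}.
The usual proper action of $B_i$ on a Hilbert space, which comes from a tree and the hyperbolic plane \cite{gj}, does not extend to $G$ either.
Indeed, put $z_0=1$ and $z_{h+1}=2^{z_h}$.
In $\hig_k$ the element $a_i^{z_h}$ has word length less than $2^{h+1}$, so every conditionally negative definite function is $O(4^h)$ at this element.
A proper such function must therefore tend to infinity extremely slowly on $\langle a_i\rangle$.

We work with measured walls \cite{cmv}, \cite{rs}.
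On each $B_i$ we construct an invariant measure on subsets, with the following feature: if one of these subsets cuts both the $\langle a_i\rangle$-coset and the $\langle a_{i+1}\rangle$-coset through an element, then it contains that element.
At the two ends of an edge of $X$, we match subsets which are \textit{complementary} on the common coset.
It follows that three consecutive sides of a polygon are never all cut.
For $k\geq 5$ the cut edges then form a tree, and the gluing meets no obstruction.
The measures themselves solve a linear equation running around the polygon.
Each step of the iteration at least halves the mass separating $1$ from a generator, while it loses little of the mass separating $1$ from its high powers.

Our argument does not cover $\hig_4$, for which the problem remains open (see Remark \ref{rem-four}).
Nor do we treat the generalized Higman groups of \cite{hh} whose vertex groups are nonsolvable.

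Two earlier constructions are close to ours.
Cornulier--Stalder--Valette \cite{csv} lift measured walls from a group to a wreath product over it.
The lifting in Subsection \ref{subsec-lift} is modeled on theirs, with digits in place of lamps.
Ashcroft \cite{ashcroft} builds measured walls on CAT(0) polygonal complexes by gluing cuts of vertex links, and obtains the Haagerup property for groups acting properly on such complexes.
In our setting the links and the stabilizers are infinite, and properness has to be achieved inside bounded subsets of the complex.
We also refer to \cite{ms} for a combination theorem for walls over free products, and to Monod \cite{monod} for variants of Higman's groups having no nontrivial quotient with the Haagerup property.

Section \ref{sec-pre} fixes terminology on measured walls and polygons of groups, and proves a lemma on paths in $X$.
In Section \ref{sec-glue} we prove a criterion for a polygon of groups to have the Haagerup property.
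In Section \ref{sec-bs} we construct measured walls on solvable Baumslag--Solitar groups.
These are combined in Section \ref{sec-higman} to prove Theorem \ref{thm-main}.

\section{Measured walls and polygons of groups}\label{sec-pre}

\subsection{Preliminaries on measured walls}

A nonnegative function on a set is \textit{proper} if its sublevel sets are finite.
A function $\psi$ on a countable group $G$ is \textit{conditionally negative definite} if there is a map $\chi$ from $G$ into a real Hilbert space with $\psi(g^{-1}h)=\| \chi(g)-\chi(h)\|^2$ for all $g, h\in G$.
The Haagerup property is equivalent to the existence of a proper conditionally negative definite function \cite[Theorem 2.1.1]{ccjjv}.

For a countable set $Y$, let $\calp(Y)$ be the standard Borel space of subsets of $Y$ other than $\emptyset$ and $Y$.
A \textit{wall measure} on $Y$ is a Borel measure $\mu$ on $\calp(Y)$ such that
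\[\mu \{ \, S\mid x\in S,\ y\notin S\, \} <\infty \quad \text{for all } x, y\in Y\]
(compare \cite[Definition 2.1]{csv}).
Such a measure is $\sigma$-finite.
We write $\mu^c$ for its image under $S\mapsto Y\setminus S$.

We say that $S$ \textit{cuts} a subset $Z\subset Y$ if $S\cap Z\in \calp(Z)$.
Restricting $\mu$ to the sets which cut $Z$ and pushing it forward by $S\mapsto S\cap Z$, we obtain a wall measure $\res_Z\mu$ on $Z$.
A wall measure on a group is \textit{invariant} if it is preserved by left multiplication.

\subsection{The complex of a polygon of groups}

The following notation is in force until the end of Section \ref{sec-glue}.

\begin{notation}\label{not-polygon}
Let $k\geq 5$.
For $i\in \Z/k\Z$, let $B_i$ and $E_i$ be countable groups, with $E_i$ embedded in both $B_{i-1}$ and $B_i$.
Assume that $E_i\cap E_{i+1}=\{ 1\}$ in $B_i$.
Let $G$ be the quotient of the free product of the $B_i$ obtained by identifying the two copies of each $E_i$.

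Let $X$ be the $2$-complex with vertex set $\bigsqcup_iG/B_i$, edge set $\bigsqcup_iG/E_i$ and face set $G$.
The edge $gE_i$ joins $gB_{i-1}$ and $gB_i$, and the face $g$ is a $k$-gon whose sides are the edges $gE_i$.
The index $i$ is called the \textit{type} of the vertex $gB_i$ and of the edge $gE_i$.
\end{notation}

With the metric of a regular right-angled hyperbolic $k$-gon, this polygon of groups is nonpositively curved.
Hence each $B_i$ embeds in $G$, and $X$ is simply connected (\cite{stallings}, \cite[Chapter II.12, in particular Theorem II.12.28]{bh}).

We regard a vertex or an edge also as a subset of $G$, namely the set of faces containing it.
Thus $g\in e$ means that $e$ is a side of the face $g$.
The link of a vertex is a simple bipartite graph: two distinct edges at the vertex are sides of at most one common face, and of none if they have the same type.

Divide each face into $k$ squares by joining its center to the midpoints of its sides.
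The links in the resulting square complex are the old links, complete bipartite graphs and $k$-cycles, so this complex is CAT(0).
Let $\psi_0(g)$ be the distance between the centers of the faces $1$ and $g$ in its $1$-skeleton.
By \cite{nr}, $\psi_0$ is conditionally negative definite.
If $\psi_0$ is bounded on a set of elements $g$, then the corresponding vertices $gB_0$ form a bounded subset of the graph $X^{(1)}$.

\subsection{Gentle paths}

Paths and geodesics are taken in the graph $X^{(1)}$.
We call a path \textit{gentle} if it has no backtracking and no three consecutive edges of it are sides of one face.
The next lemma is proved by a curvature count of the kind standard in small cancellation theory \cite{mw}.

\begin{lem}\label{lem-gentle}
Gentle paths have the following properties:
\begin{enumerate}
\item[(i)] A gentle path does not visit any vertex twice.
\item[(ii)] Let $\alpha$ be a gentle path and $\beta =(e_1,\ldots, e_r)$ a geodesic, both from a vertex $u$ to a vertex $u'\neq u$.
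Suppose that they share no edge, and no vertex other than $u$ and $u'$.
Then $r\geq k-2$, some face has the first two edges of $\alpha$ and $e_1,\ldots, e_{k-3}$ among its sides, and no face has both $e_{k-3}$ and $e_{k-2}$ as sides.
\end{enumerate}
\end{lem}

\begin{proof}
If (i) fails, a shortest closed subpath is an embedded cycle $c$, and we mark its base point.
In (ii), granting (i), $\alpha$ and $\beta$ form an embedded cycle $c$, and we mark $u$ and $u'$.
Since $k-2\geq 3$, neither a gentle path nor a geodesic runs along $k-2$ consecutive sides of a face.
So in both cases:
\begin{enumerate}
\item[($\ast$)] Every subpath of $c$ made of $k-2$ sides of one face has a marked vertex in its interior.
\end{enumerate}

Let $D\to X$ be a reduced disc diagram with boundary $c$.
As $c$ is embedded, $D$ is homeomorphic to a disc.
Each face of $D$ is embedded, because its vertices have distinct types.
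Let $F$ be the number of faces of $D$, and let $m(z)$ be the number of faces at a vertex $z$ of $D$.
Euler's formula gives
\begin{equation}\label{eq-euler}
\sum_{z\notin \partial D}(4-m(z))+\sum_{z\in \partial D}(2-m(z))=4+(k-4)F.
\end{equation}
We have $m(z)\geq 4$ for $z\notin \partial D$, since $D$ is reduced and the links of $X$ are simple and bipartite.
Call $z\in \partial D$ a \textit{tip} if $m(z)=1$.
By (\ref{eq-euler}) there are at least $4+(k-4)F$ tips, and if equality holds, then $m(z)=2$ at every other boundary vertex.

We have $F\geq 2$.
Indeed, the boundary of a face is not a gentle path.
If it were the union of $\alpha$ and $\beta$, then $\alpha$, and hence $\beta$, would have length at most $2$, contrary to $k\geq 5$.

Thus every face $Q$ of $D$ has a side not contained in $\partial D$, and the vertices of $Q$ which are not tips are exactly the ends of such sides.
In particular $Q$ has at most $k-2$ tips.
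Suppose that it has at least $k-3$.
Its remaining two or three vertices are consecutive on $\partial Q$, since each of them is adjacent to another.
The tips of $Q$ are therefore consecutive on $c$, and one of them is marked by ($\ast$).
It follows that $D$ has at most $(k-4)F+2M$ tips, where $M$ is the number of faces with a marked tip.
Hence $M\geq 2$.
A tip belongs to only one face, so this proves (i).

In (ii) we have $M=2$, and all the above estimates are equalities.
So $u$ and $u'$ are tips of distinct faces, and the face $Q$ at $u$ has $k-2$ consecutive tips, which include $u$ but not $u'$.
At most one of them is interior to $\alpha$, as $\alpha$ is gentle.
At most $k-4$ of them are interior to $\beta$, as $\beta$ is a geodesic.
Both bounds must be attained, so the first two edges of $\alpha$ and $e_1,\ldots, e_{k-3}$ are sides of $Q$.
The terminal vertex $z$ of $e_{k-3}$ is not a tip.
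Hence $z\neq u'$, so that $r\geq k-2$, and $m(z)=2$.
The latter means that $e_{k-3}$ and $e_{k-2}$ have the same type, and so they are not sides of a common face.
\end{proof}

\section{Gluing walls along trees}\label{sec-glue}

We keep Notation \ref{not-polygon}.
We call a subset $S\subset B_i$ \textit{full} if it contains every $g\in B_i$ such that $S$ cuts both $gE_i$ and $gE_{i+1}$.
The same definition applies to subsets of any vertex of $X$.
This section is devoted to the following criterion.

\begin{thm}\label{thm-criterion}
Suppose that each $B_i$ carries an invariant wall measure $\mu_i$, and that for every $i\in \Z/k\Z$,
\begin{enumerate}
\item[(1)] $\mu_i$-almost every set is full,
\item[(2)] $\res_{E_i}\mu_i=(\res_{E_i}\mu_{i-1})^c$, and
\item[(3)] for $E=E_i$ and for $E=E_{i+1}$, the function
\[B_i/E\ni e\mapsto \mu_i\{ \, S\mid 1\in S,\ S\cap e=\emptyset \, \}\]
is proper.
\end{enumerate}
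Then $G$ has the Haagerup property.
\end{thm}

Fix such measures.
For a vertex $v=gB_i$, let $\mu_v$ be the wall measure on $v$ obtained by translating $\mu_i$ by $g$.
By invariance it does not depend on the choice of $g$.
By condition (2), for every edge $e$ with ends $v$ and $w$ we have
\begin{equation}\label{eq-match}
\res_e\mu_w=(\res_e\mu_v)^c.
\end{equation}

\subsection{Configurations}

\begin{defn}
A \textit{configuration} consists of a nonempty connected subgraph $T$ of $X^{(1)}$ and a full set $S_v\in \calp(v)$ for each vertex $v$ of $T$, such that
\begin{itemize}
\item an edge $e$ at a vertex $v\in T$ belongs to $T$ if and only if $S_v$ cuts $e$, and
\item if an edge $e\in T$ has ends $v$ and $w$, then $S_w\cap e=e\setminus S_v$.
\end{itemize}
\end{defn}

Configurations form a standard Borel space $\calw$, on which $G$ acts.
For a vertex $v$, let $\calw_v$ be the set of configurations with $v\in T$.

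\begin{lem}\label{lem-tree}
In a configuration, every path in $T$ without backtracking is gentle.
In particular $T$ is a tree.
\end{lem}

\begin{proof}
Suppose that three consecutive edges of the path are sides of a face $g$.
Let $e$ be the middle one, with ends $v$ and $w$.
Fullness gives $g\in S_v$ and $g\in S_w$.
This is impossible, since $g\in e$ and the two sets are complementary on $e$.
The last assertion follows from Lemma \ref{lem-gentle} (i).
\end{proof}

\begin{lem}\label{lem-color}
For every configuration there is a function $f\colon G\to \Z/2\Z$, unique up to adding a constant, which is constant on each vertex $v\notin T$, and which on each vertex $v\in T$ differs from the indicator of $S_v$ by a constant.
\end{lem}

\begin{proof}
For $g\in G$ and $b\in B_i$, put $c_i(g, b)=1$ if the vertex $v=gB_i$ lies in $T$ and $S_v$ cuts $\{ g, gb\}$, and put $c_i(g, b)=0$ otherwise.
The formula
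\[(g, \varepsilon)b=(gb, \varepsilon +c_i(g, b))\]
defines a right action of $B_i$ on $G\times \Z/2\Z$.
By the definition of a configuration, the actions of $B_{i-1}$ and $B_i$ agree on $E_i$.
They therefore define a right action of $G$ lifting right multiplication.
The orbit of $(1, 0)$ is the graph of a function $f$ as required.
Uniqueness holds because the $B_i$ generate $G$.
\end{proof}

For fixed $g$ and $h$, the difference $f(g)-f(h)$ is a finite sum of values of the $c_i$, and is thus a Borel function on $\calw$.

\subsection{An invariant measure on configurations}

\begin{prop}\label{prop-measure}
There is a $G$-invariant measure $\lambda$ on $\calw$ such that for every vertex $v$, the map $S_v\colon \calw_v\to \calp(v)$ sends $\lambda|_{\calw_v}$ to $\mu_v$.
\end{prop}

\begin{proof}
Let $e$ be an edge at a vertex $v$.
As $\res_e\mu_v$ is $\sigma$-finite, the restriction of $\mu_v$ to the sets cutting $e$ disintegrates as $\int \mu_{v, e}^P\, d(\res_e\mu_v)(P)$.
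Here $\mu_{v, e}^P$ is a probability measure on the full sets $S$ with $S\cap e=P$, determined for almost every $P$.
Let $w$ be the other end of $e$; by Lemma \ref{lem-gentle} (i), $e$ is the only edge joining $v$ and $w$.
Define a kernel by
\[K_{v, w}(S, \cdot)=\begin{cases} \mu_{w, e}^{e\setminus S} & \text{if $S$ cuts $e$},\\ 0 & \text{otherwise}.\end{cases}\]
By (\ref{eq-match}), it is defined for $\mu_v$-almost every $S$, and we have
\begin{equation}\label{eq-reverse}
\mu_v(dS)K_{v, w}(S, dS')=\mu_w(dS')K_{w, v}(S', dS),
\end{equation}
both sides being $\int \mu_{v, e}^P\otimes \mu_{w, e}^{e\setminus P}\, d(\res_e\mu_v)(P)$.

Fix a vertex $v$, and let $S_v$ be distributed according to $\mu_v$.
For each edge cut by $S_v$, with other end $w$, choose $S_w$ according to $K_{v, w}(S_v, \cdot)$, independently for distinct edges.
Continue from each such $w$ along the edges cut by $S_w$, other than the edge by which $w$ was reached, and so on.
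By (\ref{eq-reverse}) and induction, the distribution of the set chosen at the end $w$ of any given path is at most $\mu_w$.
Hence almost everywhere all the kernels involved are defined.

This procedure yields an abstract tree, labeled by full sets, with a locally injective map to $X^{(1)}$.
The proof of Lemma \ref{lem-tree} shows that its paths without backtracking are mapped to gentle paths.
By Lemma \ref{lem-gentle} (i) the map is injective.
The labeled tree is therefore a configuration, and we obtain a measure $\lambda_v$ on $\calw_v$ under which $S_v$ has distribution $\mu_v$.

We check that $\lambda_v$ and $\lambda_w$ agree on $\calw_v\cap \calw_w$ for any two vertices $v$, $w$.
Partition this set into countably many pieces according to the path $v=u_0, u_1,\ldots, u_r=w$ joining $v$ to $w$ in the tree $T$.
On one piece, the distribution of the labels along the path under $\lambda_v$ is
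\[\mu_{u_0}(dS_0)K_{u_0, u_1}(S_0, dS_1)\cdots K_{u_{r-1}, u_r}(S_{r-1}, dS_r).\]
Applying (\ref{eq-reverse}) $r$ times turns this into their distribution under $\lambda_w$.
Given these labels, the branches leaving the path are generated by the same rule under both measures.
This proves the agreement.

Since the sets $\calw_v$ cover $\calw$, there is a unique measure $\lambda$ whose restriction to each $\calw_v$ is $\lambda_v$.
Uniqueness of disintegrations gives $g_*\lambda_v=\lambda_{gv}$ for $g\in G$, and so $\lambda$ is invariant.
\end{proof}

With $f$ as in Lemma \ref{lem-color}, we set
\[d(g, h)=\lambda \{ f(g)\neq f(h)\},\quad g, h\in G.\]
If $g$ and $h$ belong to a common vertex $v$, then
\begin{equation}\label{eq-local}
d(g, h)=\mu_v\{ \, S\mid S\text{ cuts }\{ g, h\} \, \} <\infty.
\end{equation}
By the triangle inequality $d$ is finite everywhere, and it is a left-invariant pseudometric.
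Let $\chi(g)\in L^2(\calw, \lambda)$ be the indicator of $\{ f(g)\neq f(1)\}$.
Then $d(g, h)=\| \chi(g)-\chi(h)\|^2$, and hence $g\mapsto d(1, g)$ is conditionally negative definite.

\subsection{Properness}

We now show that $d$ is proper on the faces in any bounded part of $X$.
We begin with a single vertex.

\begin{lem}\label{lem-link}
Let $v$ be a vertex and $g\in v$.
Then $e\mapsto \mu_v\{ g\in S,\ S\cap e=\emptyset \}$ is proper on the set of edges at $v$, and $g'\mapsto \mu_v\{ g'\in S,\ g\notin S\}$ is proper on $v$.
\end{lem}

\begin{proof}
The first assertion is a translate of condition (3).
For the second, let $i$ be the type of $v$ and put $b=(g')^{-1}g$.
For $E=E_i$ and $E=E_{i+1}$ we have
\[\mu_v\{ g'\in S,\ g\notin S\} =\mu_i\{ 1\in S,\ b\notin S\} \geq \mu_i\{ 1\in S,\ S\cap bE=\emptyset \}.\]
A bound on the left hand side leaves finitely many possibilities for $bE_i$ and $bE_{i+1}$, and these two cosets determine $b$.
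\end{proof}

Let $\gamma =(e_1,\ldots, e_r)$ be a geodesic with $r\geq 1$ and with vertices $v_0,\ldots, v_r$.
We call $\gamma$ \textit{exceptional} if $r\geq k-2$, the edges $e_1,\ldots, e_{k-3}$ are sides of a face, and no face has both $e_{k-3}$ and $e_{k-2}$ as sides.
Since $k-3\geq 2$, the former face is unique, and we denote it by $g_\gamma$.
If $\gamma$ is exceptional, then $(e_2,\ldots, e_r)$ is not, because $e_2,\ldots, e_{k-2}$ are not sides of one face.

\begin{lem}\label{lem-return}
Consider a configuration such that $v_0\in T$, $e_1\notin T$, and $v_j\in T$ for some $j\geq 1$.
Then $\gamma$ is exceptional and $g_\gamma \notin S_{v_0}$.
\end{lem}

\begin{proof}
Take the least such $j$, and let $\alpha$ be the path from $v_0$ to $v_j$ in the tree $T$.
By Lemma \ref{lem-tree}, we may apply Lemma \ref{lem-gentle} (ii) to $\alpha$ and $(e_1,\ldots, e_j)$.
Thus $\gamma$ is exceptional, and the first two edges of $\alpha$ are sides of $g_\gamma$.
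Let $w$ be the vertex between these two edges.
As $S_w$ is full, it contains $g_\gamma$.
As $S_{v_0}$ and $S_w$ are complementary on the first edge of $\alpha$, we get $g_\gamma \notin S_{v_0}$.
\end{proof}

\begin{lem}\label{lem-first-edge}
Let $g\in v_0$ and $h\in v_r$.
\begin{enumerate}
\item[(i)] If $\gamma$ is not exceptional, then $d(g, h)\geq \mu_{v_0}\{ g\in S,\ S\cap e_1=\emptyset \}$.
\item[(ii)] If $\gamma$ is exceptional, then $d(g, h)\geq \mu_{v_0}\{ g_\gamma \in S,\ g\notin S\}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{prop-measure}, it is enough to show that $f(g)\neq f(h)$ for every configuration in $\calw_{v_0}$ whose label $S_{v_0}$ satisfies the condition in braces.

In (i) we have $e_1\notin T$.
By Lemma \ref{lem-return}, none of $v_1,\ldots, v_r$ lies in $T$.
Successive ones among these cosets intersect, so $f$ is constant on their union, which contains $e_1$ and $h$.
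The value of $f$ on $e_1$ differs from $f(g)$, and (i) follows.

In (ii) we have $f(g)\neq f(g_\gamma)$, and we claim that none of $v_2,\ldots, v_r$ lies in $T$.
If $e_1\notin T$, this follows from Lemma \ref{lem-return}, as $g_\gamma \in S_{v_0}$.
If $e_1\in T$, then $g_\gamma \notin S_{v_1}$.
The full set $S_{v_1}$ cuts $e_1$, so it does not cut $e_2$.
The claim then follows from Lemma \ref{lem-return} applied to the nonexceptional geodesic $(e_2,\ldots, e_r)$.
Since $g_\gamma \in v_2$, we conclude that $f(h)=f(g_\gamma)\neq f(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-criterion}]
We prove the following by induction on $r\geq 0$:
for every vertex $v$, every $g\in v$ and every $C\geq 0$, only finitely many $h\in G$ with $d(g, h)\leq C$ belong to a vertex at distance $r$ from $v$.

For $r=0$ this follows from (\ref{eq-local}) and Lemma \ref{lem-link}.
Let $r\geq 1$, and for each such $h$ choose a geodesic $\gamma$ of length $r$ from $v$ to a vertex containing $h$.
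By Lemmas \ref{lem-link} and \ref{lem-first-edge}, either the first edge $e_1$ of $\gamma$ lies in a finite set, or $\gamma$ is exceptional and $g_\gamma$ lies in a finite set.
These sets depend only on $v$, $g$ and $C$.
As $e_1$ is a side of $g_\gamma$ in the latter case, there are only finitely many possibilities for $e_1$.
For each of them, let $v_1$ be its other end and fix $g_1\in e_1$.
Then $d(g_1, h)\leq C+d(g, g_1)$, and $h$ belongs to a vertex at distance $r-1$ from $v_1$.
The induction hypothesis leaves finitely many $h$.

It follows that the conditionally negative definite function $g\mapsto \psi_0(g)+d(1, g)$ is proper.
\end{proof}

\section{Baumslag--Solitar groups and digits}\label{sec-bs}

In this section we fix an integer $n$ with $q=|n|\geq 2$ and let
\[B=\bs(1, n)=\langle \, t,\, a\mid tat^{-1}=a^n\, \rangle.\]
We identify $B$ with $\Z[1/n]\times \Z$, with product $(y, l)(x, m)=(y+n^lx, l+m)$, so that $a=(1, 0)$ and $t=(0, 1)$.
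The left cosets of $\langle t\rangle$ are the \textit{columns} $\{ x\} \times \Z$, and those of $\langle a\rangle$ are the \textit{rows} $(x+n^l\Z)\times \{ l\}$.
Both $\langle t\rangle$ and $\langle a\rangle$ are identified with $\Z$ through the exponent.

Every product set $L\times A\subset B$ is full with respect to these two subgroups.
Indeed, if it cuts the column through $(x, l)$, then $x\in L$, and if it cuts the row through $(x, l)$, then $l\in A$.

\subsection{Random digits}

For nonzero $x\in \Z[1/n]$, let $\val(x)$ be the largest integer $j$ with $x\in n^j\Z$, and let $\ell(x)=\lfloor \log_q|x|\rfloor$.
Only finitely many $x$ have prescribed values of $\val(x)$ and $\ell(x)$.

Consider the compact group of sequences $\omega \in (\R/\Z)^{\Z}$ with $\omega_j=n\omega_{j+1}$ for all $j$, and let $\mathbb{P}$ be its Haar probability measure.
Each $\omega_j$ is uniformly distributed.
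Let $\Omega$ be the conull subset on which all $\omega_j$ are irrational.
For $\omega \in \Omega$, $x\in \Z[1/n]$ and $j\in \Z$, define $\dig_j(\omega, x)$ as the integer $m\in \{ 0,\ldots, q-1\}$ such that
\[\omega_{j+1}+n^{-j-1}x\in (m/q, (m+1)/q)\pmod 1.\]

\begin{lem}\label{lem-digit}
Let $x\in \Z[1/n]$ be nonzero.
\begin{enumerate}
\item[(i)] For every $\omega$, we have $\dig_j(\omega, x)\neq \dig_j(\omega, 0)$ for $j=\val(x)$.
\item[(ii)] For every $\omega$, we have $\dig_j(\omega, x)\neq \dig_j(\omega, 0)$ for $j=\ell(x)$ or for $j=\ell(x)+1$.
\item[(iii)] The probability that $\dig_j(\omega, 1)\neq \dig_j(\omega, 0)$ is $0$ if $j<0$, and is at most $2^{-j}$ if $j\geq 0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $j=\val(x)$, then $n^{-j-1}x$ lies in $q^{-1}\Z \setminus \Z$, which gives (i).

For (ii), put $j=\ell(x)$.
The digits $\dig_j(\omega, y)$ and $\dig_{j+1}(\omega, y)$ confine $\omega_{j+2}+n^{-j-2}y$ to an open arc of length $q^{-2}$.
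Since $q^{-2}\leq |n^{-j-2}x|<1/2$, the points obtained for $y=0$ and $y=x$ do not lie in the same such arc.

If $j<0$, then $n^{-j-1}$ is an integer.
If $j\geq 0$, a rotation by $\pm q^{-j-1}$ moves a uniform point out of its arc of length $1/q$ with probability $q^{-j}$.
This proves (iii).
\end{proof}

For $R\subset \Z$, write $x\sim_{\omega, R}y$ if $\dig_j(\omega, x)=\dig_j(\omega, y)$ for all $j\in R$.
Let $\Pi(\omega, R)$ be the set of classes of this equivalence relation on $\Z[1/n]$.
For $A, R\subset \Z$, define a measure on $\calp(B)$ by
\[\Lambda_{A, R}=\int_\Omega \sum_{L\in \Pi(\omega, R)}\delta_{L\times A}\, d\mathbb{P}(\omega),\]
where the Dirac masses at $\emptyset$ and $B$ are discarded.
Indexing each class by its first element in an enumeration of $\Z[1/n]$ shows that the integrand is Borel in $(\omega, A, R)$.

\begin{lem}\label{lem-equivariant}
Left multiplication by $(y, l)\in B$ sends $\Lambda_{A, R}$ to $\Lambda_{A+l, R+l}$.
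\end{lem}

\begin{proof}
The map $\omega \mapsto \omega'$ given by $\omega'_j=\omega_{j-l}-n^{-j}y$ preserves $\Omega$ and $\mathbb{P}$, and we have $\dig_{j+l}(\omega', y+n^lx)=\dig_j(\omega, x)$.
Hence $L\mapsto y+n^lL$ is a bijection from $\Pi(\omega, R)$ onto $\Pi(\omega', R+l)$.
Finally, $(y, l)(L\times A)=(y+n^lL)\times (A+l)$.
\end{proof}

Exactly one class contains $0$ and exactly one contains $x$.
So for $x\in \Z$ we have
\begin{equation}\label{eq-row}
\Lambda_{A, R}\{ 1\in S,\ a^x\notin S\} =\Lambda_{A, R}\{ 1\notin S,\ a^x\in S\} =\mathbf{1}_A(0)\, \mathbb{P}\{ 0\not\sim_{\omega, R}x\}.
\end{equation}

\subsection{Lifting walls from a column}\label{subsec-lift}

Let $\calm$ be the set of invariant wall measures $\nu$ on $\Z$ such that
\[\nu \{ \, P\mid 0\in P,\ x\notin P\, \} =\nu \{ \, P\mid 0\notin P,\ x\in P\, \} \quad \text{for all } x\in \Z.\]
We denote this common value by $\nu[x]$.
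Looking at consecutive integers between $0$ and $x$ gives $\nu[x]\leq |x|\nu[1]$.
In particular, a countable sum of measures $\nu_p\in \calm$ belongs to $\calm$ provided that $\sum_p\nu_p[1]<\infty$.

For $P\subset \Z$, put $P^\circ =\{ \, j\in \Z \mid j-4,\ldots, j\in P\, \}$.
For $\nu \in \calm$ we define
\[\Phi(\nu)=\int \Lambda_{\Z \setminus P,\, P^\circ}\, d\nu(P)\quad \text{and}\quad \tau \nu =\res_{\langle a\rangle}\Phi(\nu).\]
Both operations are countably additive in $\nu$.
The passage from $P$ to $P^\circ$ leaves room for carries, and it is what makes $\tau$ a contraction.

\begin{prop}\label{prop-lift}
Every $\nu \in \calm$ has the following properties:
\begin{enumerate}
\item[(i)] We have $\tau \nu \in \calm$ and $(\tau \nu)[1]\leq \nu[1]/2$.
\item[(ii)] The measure $\Phi(\nu)$ is an invariant wall measure on $B$, concentrated on full sets, and $\res_{\langle t\rangle}\Phi(\nu)=\nu^c$.
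\item[(iii)] For every nonzero integer $x$, we have $(\tau \nu)[x]\geq \nu[\ell(x)]-5\nu[1]$.
\item[(iv)] If $\nu[x]\to \infty$ as $|x|\to \infty$, then $e\mapsto \Phi(\nu)\{ 1\in S,\ S\cap e=\emptyset \}$ is proper on the set of all rows and columns.
\end{enumerate}
\end{prop}

\begin{proof}
The measure $\Phi(\nu)$ is invariant by Lemma \ref{lem-equivariant} and the invariance of $\nu$.
Hence $\tau \nu$ is invariant, and by (\ref{eq-row}) it satisfies the symmetry in the definition of $\calm$.
If $0\notin P$, then $P^\circ$ contains none of $0,\ldots, 4$.
By (\ref{eq-row}) and Lemma \ref{lem-digit} (iii),
\[(\tau \nu)[1]\leq \sum_{j\geq 5}2^{-j}\nu \{ 0\notin P,\ j\in P\} \leq \nu[1]\sum_{j\geq 5}j2^{-j}=\frac{3}{8}\nu[1].\]
This proves (i).

For $P\in \calp(\Z)$, the set $L\times (\Z \setminus P)$ cuts $\langle t\rangle$ exactly when $L$ is the class of $0$, and it then meets $\langle t\rangle$ in $\Z \setminus P$.
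So $\res_{\langle t\rangle}\Phi(\nu)=\nu^c$.
The sets cutting $\{ 1, t\}$ or $\{ 1, a\}$ thus have finite measure.
As $t$ and $a$ generate $B$, invariance shows that $\Phi(\nu)$ is a wall measure.
It is concentrated on product sets, and (ii) follows.

For $j\in \Z$, let $U_j$ be the union of the columns $\{ x\} \times \Z$ with $x\neq 0$ and $j\in \{ \val(x), \ell(x)\}$.
Suppose that $0\notin P$ and that $P$ contains $j-4,\ldots, j+1$, so that $j, j+1\in P^\circ$.
If $L\in \Pi(\omega, P^\circ)$ is the class of $0$, then $L\times (\Z \setminus P)$ contains the identity, and it misses $U_j$ by Lemma \ref{lem-digit} (i), (ii).
If a set $P$ contains $j$ but not all of $j-4,\ldots, j+1$, then for one of the five pairs of consecutive integers in this range, it contains the member nearer to $j$ and not the other.
Each of these five events has measure $\nu[1]$.
Therefore
\begin{equation}\label{eq-miss}
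\Phi(\nu)\{ 1\in S,\ S\cap U_j=\emptyset \} \geq \nu[j]-5\nu[1].
\end{equation}
Since $a^x\in U_{\ell(x)}$, this gives (iii).

For (iv), consider the rows and columns at which the function is at most a given constant.
For a column $\{ x\} \times \Z$ with $x\neq 0$, inequality (\ref{eq-miss}) bounds both $|\val(x)|$ and $|\ell(x)|$.
So there are finitely many such columns.
At a row $(x+n^l\Z)\times \{ l\}$, the function is at least $\nu \{ 0\notin P,\ l\in P\} =\nu[l]$, and hence $|l|$ is bounded.
If $x\notin n^l\Z$, then $\val$ takes a constant value $j<l$ on $x+n^l\Z$.
The row then lies in $U_j$, and (\ref{eq-miss}) bounds $|j|$.
As $n^j\Z/n^l\Z$ is finite, there are finitely many such rows.
\end{proof}

\subsection{Walls cutting no column}

To start the iteration we need walls which impose nothing on $\langle t\rangle$.
We set
\[\Theta =\sum_{j\in \Z}\Lambda_{\Z, \{ j, j+1\}},\quad \sigma =\res_{\langle a\rangle}\Theta \quad \text{and}\quad \sigma'=\sum_{j\geq 7}\res_{\langle a\rangle}\Lambda_{\Z, \{ j, j+1\}}.\]

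\begin{lem}\label{lem-seed}
The measure $\Theta$ is an invariant wall measure on $B$, concentrated on full sets, and $\res_{\langle t\rangle}\Theta =0$.
The measures $\sigma'\leq \sigma$ belong to $\calm$ and satisfy
\[\sigma[1]\leq 4,\quad \sigma'[1]\leq 1/32,\quad \text{and}\quad \sigma'[x]\geq 1\ \text{ whenever } \ell(x)\geq 7.\]
\end{lem}

\begin{proof}
By Lemma \ref{lem-equivariant}, $\Theta$ is invariant under $B$, and each of its summands is invariant under $\langle a\rangle$.
The sets involved have the form $L\times \Z$, so they are full and cut no column.
By (\ref{eq-row}) and Lemma \ref{lem-digit} (iii), we have $\sigma[1]\leq 2\sum_{j\geq 0}2^{-j}=4$ and $\sigma'[1]\leq 2\sum_{j\geq 7}2^{-j}=1/32$.
As in Proposition \ref{prop-lift}, it follows that $\Theta$ is a wall measure and that $\sigma, \sigma'\in \calm$.
If $\ell(x)\geq 7$, the summand with $j=\ell(x)$ contributes $1$ to $\sigma'[x]$, by Lemma \ref{lem-digit} (ii).
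\end{proof}

\section{An application to Higman groups}\label{sec-higman}

Let $G$ be the group in Theorem \ref{thm-main}.
It is of the form in Notation \ref{not-polygon}, with $E_i=\langle a_i\rangle$ and with $B_i=\bs(1, n_i)$ generated by $t=a_i$ and $a=a_{i+1}$.
We write $\ell_i$, $\Phi_i$, $\tau_i$, $\Theta_i$, $\sigma_i$ and $\sigma_i'$ for the objects of Section \ref{sec-bs} associated with $B_i$.

\begin{prop}\label{prop-cyclic}
There are measures $\nu_i\in \calm$, $i\in \Z/k\Z$, such that for every $i$,
\begin{equation}\label{eq-cyclic}
\nu_{i+1}=\sigma_i+\tau_i\nu_i,
\end{equation}
and $\nu_i[x]\to \infty$ as $|x|\to \infty$.
\end{prop}

\begin{proof}
We define
\[\nu_{i+1}=\sum_{p=0}^\infty \tau_i\tau_{i-1}\cdots \tau_{i-p+1}\sigma_{i-p},\]
where the term with $p=0$ is $\sigma_i$.
By Proposition \ref{prop-lift} (i) and Lemma \ref{lem-seed}, we have $\nu_{i+1}[1]\leq \sum_p4\cdot 2^{-p}=8$, and hence $\nu_{i+1}\in \calm$.
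Equation (\ref{eq-cyclic}) holds because $\tau_i$ is countably additive.

Fix $i$ and put $\eta_p=\tau_i\cdots \tau_{i-p+1}\sigma'_{i-p}$, so that $\nu_{i+1}\geq \sum_p\eta_p$.
For $x\in \Z$, define $x_0=x$ and $x_{s+1}=\ell_{i-s}(x_s)$ as long as $x_s\neq 0$.
Suppose that $x_{p+1}$ is defined and at least $7$.
We apply Proposition \ref{prop-lift} (iii) $p$ times, and bound the error terms by Proposition \ref{prop-lift} (i).
Together with Lemma \ref{lem-seed}, this gives
\begin{equation}\label{eq-half}
\eta_p[x]\geq \sigma'_{i-p}[x_p]-5\sum_{s=0}^{p-1}2^{-s}\sigma'_{i-p}[1]\geq 1-\frac{10}{32}>\frac{1}{2}.
\end{equation}
For each fixed $p$, the assumption on $x_{p+1}$ holds for all but finitely many $x$.
Hence for every $N$ we have $\nu_{i+1}[x]\geq N/2$ for all but finitely many $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
With $\nu_i$ as in Proposition \ref{prop-cyclic}, set $\mu_i=\Theta_i+\Phi_i(\nu_i)$.
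By Proposition \ref{prop-lift} (ii) and Lemma \ref{lem-seed}, this is an invariant wall measure on $B_i$ concentrated on full sets, and $\res_{E_i}\mu_i=\nu_i^c$.
By (\ref{eq-cyclic}),
\[\res_{E_i}\mu_{i-1}=\sigma_{i-1}+\tau_{i-1}\nu_{i-1}=\nu_i.\]
Thus conditions (1) and (2) of Theorem \ref{thm-criterion} hold.
Condition (3) follows from Proposition \ref{prop-lift} (iv), since $\mu_i\geq \Phi_i(\nu_i)$.
Hence $G$ has the Haagerup property.
\end{proof}

\begin{rem}
By (\ref{eq-local}), the pseudometric we constructed satisfies $d(1, a_i^x)=2\nu_i[x]$.
For $\hig_k$ and the towers $z_h$ of Section \ref{sec-intro}, inequality (\ref{eq-half}) gives $d(1, a_i^x)\geq h-3$ whenever $|x|\geq z_h$.
So $d$ grows on $\langle a_i\rangle$ at least like the iterated logarithm $\log^*$.
\end{rem}

\begin{rem}\label{rem-four}
The measures $\mu_i$ exist for $k=4$ as well, but Lemma \ref{lem-gentle} then fails.
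The relation $a_ia_{i+1}a_i^{-1}a_{i+1}^{-n_i}=1$ gives four squares around a vertex of $X$, and the boundary of their union is a closed gentle path.
The procedure in Proposition \ref{prop-measure} may therefore reach a vertex twice with different labels, and we obtain no conclusion for $\hig_4$.
\end{rem}

\end{document}
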